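\documentclass[11pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=2.25cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gr}{\mathsf{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\BE}{BE}
\DeclareMathOperator{\UST}{UST}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\title{A spectral criterion for the scaling limit of\\ uniform spanning trees of transitive graphs}
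\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the uniform spanning tree of a vertex-transitive graph on $n$ vertices converges to the Brownian continuum random tree, in the Gromov--Hausdorff--Prokhorov topology, as soon as the intersection time of the random walk exceeds its relaxation time by an explicit factor $n^{o(1)}$. The condition involves only the eigenvalues of the graph, and it is optimal up to this factor. No bubble condition or degree bound is needed, and the walk may take much longer to mix than the diameter of the tree. For example, the result applies to every connected Cayley graph of $\mathrm{SL}_2(\mathbb F_Q)$ as $Q\to\infty$. The main step is a growth estimate for loop-erased random walk which holds on all finite transitive graphs. Its proof replaces the separation lemmas used on lattices by a triangle inequality for two-arm probabilities.
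\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of Aldous \cite{Ald}, the \textbf{uniform spanning tree} (UST) of the complete graph rescales to the Brownian \textbf{continuum random tree} (CRT). The same limit is expected on all high-dimensional graphs, and the basic problem is to say what high-dimensional should mean. Archer and Shalev \cite{ASc} pose this universality problem for their $k$-choice spanning trees. The present paper concerns the case $k=1$, which is the UST.

Peres and Revelle \cite{PR} proved finite-dimensional convergence for transitive graphs on $n$ vertices under two hypotheses: the \emph{bubble sum} $\sum_{t\le\sqrt n}(t+1)\Pb_x(X_t=x)$ is bounded, and the mixing time is at most $n^{1/2-\eps}$. Following work of Michaeli, Nachmias and Shalev \cite{MNS} on the diameter, Archer, Nachmias and Shalev \cite{ANS} obtained Gromov--Hausdorff--Prokhorov (GHP) convergence under the same hypotheses. Dense graphs were treated in \cite{ASd}, and Schweinsberg \cite{Sch} proved finite-dimensional convergence on the four-dimensional torus. In each of these settings distances in the tree are much larger than the mixing time, so that the contribution of a single mixing time can be discarded.

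We remove the bubble condition and this restriction together. Let $G$ be a finite connected vertex-transitive graph on $n$ vertices, let $P$ be the transition matrix of simple random walk, and let $0=\lambda_1<\lambda_2\le\dots\le\lambda_n$ be the eigenvalues of $\Delta=I-P$. Set
\[
\tau=\frac1{\lambda_2},\qquad t_*=\Big(\sum_{j\ge2}\lambda_j^{-2}\Big)^{1/2}.
\]
Thus $\tau$ is the \textbf{relaxation time}. By a result of Peres, Sauerwald, Sousi and Stauffer \cite{PSSS}, $t_*$ is the order of the time needed for two independent trajectories to intersect. We write $d_n$ for the graph metric on $\UST(G)$, $\mu_n$ for the uniform measure, and $D_n$ for the median of $d_n(x,y)$ when $x,y$ are independent and uniform. The CRT $(\mathcal T,d,\mu)$ is coded by twice the standard Brownian excursion.

\begin{theorem}\label{thm:main}
Let $(G_n)$ be connected vertex-transitive graphs with $n\to\infty$ vertices, and suppose that
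\begin{equation}\label{eq:hyp}
\frac{\log(t_*/\tau)}{\sqrt{\log n\log\log n}}\longrightarrow\infty .
\end{equation}
Then, with respect to the GHP topology,
\[
\Big(\UST(G_n),\ \frac{\sqrt{2\log2}}{D_n}\,d_n,\ \mu_n\Big)\overset{(d)}{\longrightarrow}(\mathcal T,d,\mu).
\]
\end{theorem}

Every graph satisfies $\tau\le t_*$, and \eqref{eq:hyp} asks for a subpolynomial improvement on this. Some improvement is needed, since on the cycle $\tau$ and $t_*$ are comparable and the UST is a path.

\begin{corollary}\label{cor:main}
Fix $\eps>0$ and $d\ge2$. The conclusion of Theorem \ref{thm:main} holds for
\begin{enumerate}[(i)]
\item connected transitive graphs with $\tau\le n^{1/2-\eps}$;
\item connected transitive graphs in which $\lambda_2$ has multiplicity at least $n^\eps$;
\item connected Cayley graphs of $\mathrm{SL}_d(\mathbb F_Q)$, $Q\to\infty$, with arbitrary generating sets.
\end{enumerate}
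\end{corollary}

Part (i) holds because $t_*^2\ge(n-1)/4$. It shows that the bubble condition of \cite{PR,ANS} is needed only to identify the order of $D_n$. Part (ii) is immediate. It implies (iii), because the eigenspace of $\lambda_2$ is a representation of the group with no invariant vector, and so has dimension at least $(Q-1)/2$ \cite{LS}.

An example of the new regime is the Cartesian product of a $k$-clique with a bounded-degree transitive expander on about $k^{\eps}$ vertices. Here $\tau$ is of order $k$ and $t_*/\tau$ is of order $k^{\eps/2}$, so the theorem applies although the mixing time is almost linear in $n$. On such graphs one has to exclude that the length of a branch is carried by short stretches of time near its endpoints, which would make the tree look like a star. Cai \cite{Cai} recently proved that the mean distance in the UST of any transitive graph is at least $\sqrt n-1$, but this does not suffice when $\tau\gg\sqrt n$. We need the following comparison between scales. Here $X$ is the continuous-time walk, $\LE$ denotes loop-erasure and $|\cdot|$ counts vertices.

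\begin{theorem}\label{thm:growth}
There is an absolute constant $C$ such that the following holds on every connected transitive graph with sufficiently many vertices. If $\tau\le t\le t_*$ and $\zeta$ is an independent exponential time with mean $t$, then
\[
\E\,|\LE(X[0,\zeta])|\ \ge\ e^{-C\sqrt{\log n\log\log n}}\ \frac t\tau\ \E\max_{u\le\tau}|\LE(X[0,u])| .
\]
\end{theorem}

On $\mathbb Z^2$ and $\mathbb Z^3$, scales are compared using separation lemmas \cite{Mas,Shi}, which rely on Euclidean geometry and Harnack inequalities. Neither is available here. We use instead that ``lying in different trees'' satisfies a triangle inequality. This allows two long disjoint arms leaving a short path to be moved to opposite sides of that path, at a cost which does not depend on their length. Theorem \ref{thm:main} then follows by a coupling with the complete graph, in the manner of \cite{PR,Sch}.

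\medskip\noindent\textbf{Organization.} Section \ref{sec:prelim} collects the tools. Section \ref{sec:local} studies loop-erased walks of short duration, and Section \ref{sec:arms} contains the two-arm inequalities. Theorems \ref{thm:growth} and \ref{thm:main} are proved in Sections \ref{sec:growth} and \ref{sec:GHP}. Section \ref{sec:open} lists some open questions.

\section{Preliminaries and constructions}\label{sec:prelim}

Throughout, $G=(V,E)$ is transitive, $n$ is large, $c_{xy}=P(x,y)$, and
\[
L=\lceil\log n\rceil,\qquad K=\big\lceil\exp\sqrt{L\log L}\,\big\rceil .
\]
We write $a\lesssim b$ if $a\le Cb$, and $a\lessapprox b$ if $a\le K^Cb$, with $C$ an absolute constant. An event is \textbf{negligible} if its probability is smaller than every power of $1/n$. We have $1/2\le\tau\le n^3$ and $t_*\le n^4$. All deterministic times below are at most $n^6$, and all killing rates lie in $[n^{-5},2]$.

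The walk $X$ jumps at rate one and, unless stated otherwise, starts at a uniform vertex. We put $\Gamma_t=\LE(X[0,t])$ and $\gamma^p=\Gamma_{\zeta_p}$, where $\zeta_p$ is an independent exponential time of rate $p$. Paths are simple and oriented.

\subsection{Gromov--Hausdorff--Prokhorov topology}\label{sec:topology}

We refer to \cite{ANS} for the definitions and use the following criterion (\cite[Theorem 6.1]{ALW}, see also \cite[Section 6]{ANS}). Random finite metric measure spaces converge to the CRT in the GHP topology if
\begin{enumerate}[(a)]
\item for each $j$, the distances between $j$ independent samples converge in law to those in the CRT;
\item for each $\eps>0$, the reciprocal of the smallest mass of a ball of radius $\eps$ is tight.
\end{enumerate}

\subsection{Capacity and loop-erased random walk}

We recall some standard facts; see \cite[Chapters 2 and 4]{LP} and \cite[Chapter 9]{LL}. For $D\subset V$, let $\Gr^D_p$ be the inverse of $\Delta+p$ on $V\setminus D$, extended by zero. For $A$ disjoint from $D$, the \textbf{equilibrium measure} $e^D_{p,A}$ is the measure on $A$ with $\Gr_p^De^D_{p,A}=1$ on $A$. Its total mass is $\Cp^D_p(A)$. We omit $D$ when it is empty. With $h_{p,A}(y)=\Pb_y(X[0,\zeta_p]\cap A=\emptyset)=1-\Gr_pe_{p,A}(y)$, we have
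\[
e_{p,A}(z)=p+\sum_yc_{zy}h_{p,A}(y),\qquad \Cp_p(A)=p\sum_y(1-h_{p,A}(y)).
\]
The measure $\nu_{p,A}=e_{p,A}/\Cp_p(A)$ minimises $\ip\nu{\Gr_p\nu}$ over probability measures on $A$, and the minimum is $1/\Cp_p(A)$. As $A$ grows, its capacity increases while $e_{p,A}(z)$ and $\nu_{p,A}(z)$ decrease. Also $\Cp^D_p(S)\ge e_{p,Z}(S)$ whenever $D\cup S\subset Z$.

Write $H[A]$ for a principal submatrix, and $\det_0H[A]$ for the determinant of the quadratic form $H[A]$ on vectors of sum zero. Then, for disjoint sets,
\begin{align}
\det\Gr^D_p[A\cup A']&=\det\Gr^D_p[A]\,\det\Gr_p^{D\cup A}[A'],\label{eq:chain}\\
\Cp_p^D(A)\det\Gr^D_p[A]&=|A|\,{\det}_0\Gr^D_p[A].\label{eq:det0}
\end{align}
For a path $\eta$, let $c(\eta)$ be the product of $c_{xy}$ over its edges and $W^D_p(\eta)=c(\eta)\det\Gr^D_p[\eta]$. If $\eta$ starts at $x$, then
\begin{equation}\label{eq:lerw}
\Pb_x\big(\gamma^p=\eta,\ X[0,\zeta_p]\cap D=\emptyset\big)=pW_p^D(\eta).
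\end{equation}
Hence the law of $\gamma^p$ is invariant under reversal. Moreover, given an initial segment $A$ of $\gamma^p$ and the next vertex $y$, the rest is the loop-erasure of a killed walk from $y$ conditioned to avoid $A$.

An \textbf{arm} of $A$ at $i\in A$ is a path $\alpha$, possibly a single vertex, which starts at $i$ and has no other vertex in $A$. By \eqref{eq:lerw},
\begin{equation}\label{eq:arm}
\sum_{\alpha\text{ arm at }i}c(\alpha)\det\Gr^A_p[\alpha\setminus A]=e_{p,A}(i)/p .
\end{equation}

Set $B_p=\Gr_p^2(x,x)=n^{-1}\sum_j(\lambda_j+p)^{-2}$ and $\kappa_p=1/(pB_p)$. The next argument is taken from \cite{PSSS}.

\begin{lemma}\label{lem:cap}
Let $Z_x=\int_0^{\zeta_p}\Gr_p(x,X_t)\,dt$. Outside a negligible event, $\max_xZ_x\le L^2B_p$. Moreover $\E\Cp_p(X[0,\zeta_p])\le16\kappa_p$.
\end{lemma}
\begin{proof}
We have $\E_yZ_x=\Gr^2_p(x,y)\le B_p$, with equality if $y=x$. The Markov property gives $\E_yZ_x^j\le j!B_p^j$, which proves the first claim and shows that $\Pb_x(Z_x\ge B_p/2)\ge1/8$. Let $R=X[0,\zeta_p]$ and $R'=\{x\in R:Z_x\ge B_p/2\}$. By the strong Markov property, $R'$ meets any fixed set with at least $1/8$ of the probability that $R$ does. So $\E\Cp_p(R)\le8\E\Cp_p(R')$. Finally, $\Cp_p(R')B_p/2\le\ip{e_{p,R'}}Z\le\zeta_p$.
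\end{proof}

For $p=1/\tau$ we have $nB_p\ge t_*^2/4$. Cutting time into intervals of length $\tau$, we deduce that if $Y$ is an independent walk with uniform starting point, then
\begin{equation}\label{eq:inter}
\Pb_x\big(X[0,u]\cap Y[0,v]\ne\emptyset\big)\lesssim uv/t_*^2\qquad(u,v\ge\tau).
\end{equation}

\subsection{Backward erasure}\label{sec:reversal}

Let $\BE(\omega)$ be obtained by reversing a finite walk $\omega$, erasing its loops, and reversing again. The following is due to Lawler \cite[Section 7.2]{Law}.

\begin{lemma}\label{lem:rev}
There is a bijection $\omega\mapsto\tilde\omega$ of finite walks which preserves the endpoints and the multiset of steps, and satisfies $\LE(\tilde\omega)=\BE(\omega)$.
\end{lemma}
\begin{proof}
Give each directed edge a formal variable, and let $Q$ be the resulting matrix. The generating function of the walks with $\LE(\omega)=\eta$ is the weight of $\eta$ times $\det(I-Q)^{-1}[\eta]$. The walks with $\BE(\omega)=\eta$ have the same generating function.
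\end{proof}

Suppose that $\omega$ starts at the end of a path $\eta$. Let $z$ be the earliest vertex of $\eta$ that $\omega$ visits, and $\omega'$ the part of $\omega$ from its last visit to $z$ onwards. The loop-erasure of the concatenation consists of $\eta$ up to $z$, followed by the \textbf{new part} $\LE(\omega')$. To \textbf{rearrange} $\omega$ relative to $\eta$ is to replace $\omega'$ by $\tilde\omega'$, keeping the jump times. This preserves the law of $X[0,t]$, as well as its range and its endpoint, and it turns the new part into $\BE(\omega')$.

\subsection{Hilbert space embeddings}

A map $\Phi$ from $V$ to a Hilbert space is \textbf{invariant} if its Gram matrix is invariant under automorphisms of $G$. We extend $\Phi$ linearly to signed measures, and define its energy by $\cD(\Phi)=\sum_yc_{xy}|\Phi(y)-\Phi(x)|^2$, which does not depend on $x$.

\begin{lemma}\label{lem:LZ}
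Let $Z_t$ be the sum of the increments of $\Phi(X)$ over those jumps in $[0,t]$ which use a given invariant set of edges. Let $\cD'$ be the contribution of these edges to $\cD(\Phi)$. Then $\E\sup_{t\le u}|Z_t|^2\lesssim\cD'u$. If the increments have norm at most $\delta$, then $\E|Z_u|^4\lesssim(\cD'u)^2+\delta^2\cD'u$. In particular, $\E\diam\Phi(X[0,u])^2\lesssim\cD(\Phi)u$.
\end{lemma}
\begin{proof}
We use the decomposition of Lyons and Zheng \cite{LZ}. Compensating $Z$ gives a martingale $N$ with predictable quadratic variation $\cD't$. The time-reversed walk gives another one, $\hat N$. The compensators cancel in the identity $2Z_t=N_t-(\hat N_u-\hat N_{u-t})$. Now apply the inequalities of Doob and Burkholder. By invariance the starting point is irrelevant.
\end{proof}

Until the end of Section \ref{sec:growth} we \textbf{fix} $q\in[1/t_*,1/\tau]$, and write $\cL=\E|\gamma^q|$ and $\nu_A=\nu_{q,A}$. For $q\le p\le\Lambda$, let $\psi_{p,\Lambda}$ be an embedding with Gram matrix $H=(\Gr_q-\Gr_p)\mathbf 1\{\Delta\le\Lambda\}$. Comparing eigenvalues shows that $\psi=\psi_{p,\Lambda}$ satisfies
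\begin{equation}\label{eq:psi}
\Gr_p\preceq\Gr_q-H\preceq(1+p/\Lambda)\Gr_p,\qquad\cD(\psi)\le4\Lambda/\kappa_p,\qquad|\Delta\psi(x)|^2\le\Lambda\cD(\psi).
\end{equation}
By transitivity $|\psi(x)|$ is constant, so $\ip\alpha{H\alpha}=|\psi(x)|^2-\Var_\alpha\psi$ for each probability measure $\alpha$. Since $\nu_A$ minimises energy, it follows that for every probability measure $\alpha$ on $A$,
\begin{equation}\label{eq:energy}
\ip{\nu_A}{\Gr_p\nu_A}-\Var_{\nu_A}\psi\ \le\ (1+p/\Lambda)\ip\alpha{\Gr_p\alpha}-\Var_\alpha\psi .
\end{equation}

\section{Loop-erased walks of short duration}\label{sec:local}

\subsection{Length}

Let $\xi_t=\max_{u\le t}|\Gamma_u|$, and let $b(t)$ be the least integer $k\ge L^3$ with $\Pb(\xi_t>k)\le e^{-L^2}$. By reversibility and transitivity, $\max_{u\le t}|\BE(X[u,t])|$ has the law of $\xi_t$, whatever the starting point.

\begin{lemma}\label{lem:height}
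\begin{enumerate}[(a)]
\item For $u\le t$ and integers $k\ge1$, we have $\Pb(|\Gamma_u|>2k)\le\Pb(\xi_t>k)^2$.
\item Start $X$ at the end of any path. Except with probability $n^{O(1)}e^{-2L^2}$, the new part has at most $4b(t)$ vertices at all times up to $t$. Hence $b(jt)\le4jb(t)$ for integers $1\le j\le n^7$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply Lemma \ref{lem:rev} to the part of $X[0,u]$ from its last visit to the $(k+1)$th vertex of $\Gamma_u$ onwards. This shows that $\Pb(|\Gamma_u|>2k)$ is the probability that $|\Gamma_u|>k$ and that the backward erasure of this part has more than $k$ vertices. The last visit comes no earlier than the first time at which $|\Gamma|>k$. Apply the strong Markov property at that time.

(b) The walk makes more than $L^3$ jumps in a unit of time with probability at most $e^{-L^3}$. By (a) and a union bound over integer times, $\Pb(\xi_t>3b(t))\le n^{O(1)}e^{-2L^2}$. By rearrangement, the size of the new part at a fixed time is stochastically at most $\xi_t$. A second union bound over integer times completes the proof.
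\end{proof}

Call $s\in[K,\tau]$ a \textbf{fast scale} if $b(s)\ge L^5b(s/K)$. For a fast scale we always write
\[
p=1/s,\qquad\kappa=\kappa_p,\qquad\ell=4L^2b(s/K).
\]

\begin{lemma}\label{lem:fast}
For each $u\le\tau$, either $b(u)\lessapprox1$ or there is a fast scale $s\le u$ with $\ell\gtrapprox b(u)$. At every fast scale, $\Pb(|\gamma^p|>8\ell)\gtrsim K^{-3}$.
\end{lemma}
\begin{proof}
Run through $u,u/K,u/K^2,\dots$, and stop at the first value $s$ which is fast or smaller than $K$. There are $O(L/\log K)$ steps and each reduces $b$ by at most $L^5$, so $b(s)\gtrapprox b(u)$ by the choice of $K$. The first claim now follows from Lemma \ref{lem:height}(b).

Let $s$ be fast, $w=s/K$ and $f(k)=\Pb(\xi_s>k)$. With $\eps=n^{O(1)}e^{-2L^2}$, Lemma \ref{lem:height} gives
\[
f(k+\ell)\le\sum_{i<K}\Pb(|\Gamma_{iw}|>k)+\eps,\qquad\text{and so}\qquad f(2k+\ell)\le Kf(k)^2+\eps .
\]
Suppose that $f(10\ell)\le1/(4K)$. Iterating the second inequality $j$ times gives $f(11\cdot2^j\ell)\le2^{-2^j}+2\eps$. Then $b(s)\lesssim L^2\ell\lesssim L^4b(w)$, a contradiction. So the first inequality yields $t\in[w,s]$ with $\Pb(|\Gamma_t|>9\ell)\gtrsim K^{-2}$. By Lemma \ref{lem:height}(b), $\Pb(|\Gamma_v|>8\ell)\gtrsim K^{-2}$ for every $v\in[t-w,t]$, and $\zeta_p$ falls in this interval with probability of order $1/K$.
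\end{proof}

\subsection{Capacity}

The next proof adapts the idea of Lyons, Peres and Schramm \cite{LPS} of comparing the future of a walk with an independent copy.

\begin{lemma}\label{lem:fat}
Let $A\subset V$, $y\notin A$ and $p,w,\eps>0$. Run the walk from $y$ until $\zeta_p$, conditioned to avoid $A$. On $\{\zeta_p>w\}$, let $\beta$ be the longest common initial segment of $\Gamma_w$ and $\gamma^p$. Up to a negligible error,
\[
\Pb\Big(\zeta_p>w,\ \ \Cp_p(A\cup\beta)-\Cp_p(A)<\frac{\eps^4(pw)^3}{4L^2}\kappa_p\Big)\le4\eps .
\]
\end{lemma}
\begin{proof}
Put $h=h_{p,A}$. The conditioning has probability $h(y)\ge p/(1+p)$, so negligible events remain negligible. The conditioned walk is a Markov chain killed at rate $p/h$. It therefore spends expected time at most $\eps w$ in the set $\{h<\eps pw\}$.

For $t<w\wedge\zeta_p$, let $\iota$ be the least index of a vertex of $\Gamma_t$ visited during $[t,\zeta_p]$, and let $F$ be the distribution function of $\iota$ given the past at time $t$. Then $F(\iota)\le\eps$ with probability at most $\eps$. Note that $F(\iota)$ is the probability that an independent conditioned walk from $X_t$ hits $\Gamma_t[0,\iota]$, and that $\Gamma_t[0,\iota]\subset\beta$ if $\zeta_p>w$. Thus $f=h-h_{p,A\cup\beta}\ge0$ satisfies $f(X_t)\ge F(\iota)h(X_t)$.

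By Markov's inequality, except with probability $4\eps$, on $\{\zeta_p>w\}$ we have $f(X_t)\ge\eps^2pw$ for at least half of the times $t\le w$. Let $m$ be the occupation measure of $X[0,w]$. By Cauchy--Schwarz and Lemma \ref{lem:cap},
\[
(\eps^2pw^2/2)^2\le\ip mf^2\le\ip m{\Gr_pm}\,\ip f{(\Delta+p)f}\le wL^2B_p\big(\Cp_p(A\cup\beta)-\Cp_p(A)\big).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:margin}
Let $s$ be fast. Outside a negligible event, for every $t\le\zeta_p$ with $|\Gamma_t|>\ell$, deleting the first $\ell$ vertices of $\Gamma_t$ decreases $\Cp_p$ by at least $\kappa/K^4$.
\end{corollary}
\begin{proof}
Cut $\gamma^p$ into consecutive groups of $4b(w)$ vertices, where $w=s/K$. Apply Lemma \ref{lem:fat} with $\eps=1/10$ to the walk generating the path after a given group. Outside a negligible event, $\beta$ lies in the next group, and this group can be complete only if the walk lives longer than $w$. So, given the earlier groups, the next one is complete and adds less than $\kappa/K^4$ to the capacity with probability at most $1/2$.

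The last $\ell$ vertices contain at least $L^2-2$ consecutive complete groups. Hence it is negligible that $|\gamma^p|>\ell$ and that these vertices add less than $\kappa/K^4$. By reversal, the same holds for the first $\ell$ vertices. Finally, the expected number of visits of $(\Gamma_t)_{t\le\zeta_p}$ to a set of paths is $1+s$ times the probability that $\gamma^p$ lies in that set.
\end{proof}

\subsection{Balanced edges}

An edge $f$ of a path $\eta$ splits its vertices into an initial part $I_f$ and a final part $J_f$. We call $f$ \textbf{balanced} if $\nu_\eta(I_f)$ and $\nu_\eta(J_f)$ both exceed $K^{-25}$. Recall that $\nu_\eta$ refers to the rate $q$, which may be far smaller than $p$.

\begin{proposition}\label{prop:balanced}
If $s$ is fast and $\ell\le j<2\ell$, then with probability at least $K^{-35}$ the $j$th edge of $\gamma^p$ exists and is balanced.
\end{proposition}
\begin{proof}
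Call this probability $\pi$. Put $\eps=K^{-25}$, $\Lambda=4K^8p$ and $\psi=\psi_{p,\Lambda}$. Let $\Theta_t$ be the $\nu_{\Gamma_t}$-mass of the vertices of $\Gamma_t$ after the first $j$. Consider the event that Corollary \ref{cor:margin} applies and
\[
\Theta_{\zeta_p}\ge1/2,\qquad\Cp_p(X[0,\zeta_p])\le K^4\kappa,\qquad\diam\psi(X[0,\zeta_p])^2\le K^{12}/\kappa .
\]
The first condition has probability $\gtrsim K^{-3}$ by Lemma \ref{lem:fast} and reversal. The other two fail with probability $O(K^{-4})$ by Lemmas \ref{lem:cap} and \ref{lem:LZ}. So the event has probability $\gtrsim K^{-3}$.

Suppose that it occurs and that the $j$th edge of $\gamma^p$ is not balanced, so that $\Theta_{\zeta_p}\ge1-\eps$. Let $t_1$ be the last time before $\zeta_p$ at which $\Theta$ jumps out of $[0,\eps]$, and $t_2$ the first time from $t_1$ onwards at which $\Theta\ge1-\eps$. The path $A=\Gamma_{t_2}$ consists of an initial segment $A'$ of $\Gamma_{t_1-}$, which contains the set $I$ of its first $j$ vertices, followed by a set $S\subset X[t_1,t_2]$. We have $\nu_A(I)\le\eps$ and, by monotonicity, $\nu_A(A'\setminus I)\le\nu_{A'}(A'\setminus I)\le\Theta_{t_1-}\le\eps$. So $\nu_A(S)\ge1-2\eps$, and \eqref{eq:energy} with $\alpha=\nu_{p,A}$ gives
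\[
\frac{(1-2\eps)^2}{\Cp_p(S)}\le\frac{1+K^{-8}/4}{\Cp_p(A)}+\diam\psi(S)^2+2\eps\,\frac{K^{12}}\kappa .
\]
By Corollary \ref{cor:margin}, $\Cp_p(S)\le(1-K^{-8})\Cp_p(A)$. It follows that $\diam\psi(S)^2\ge K^{-12}/(2\kappa)$.

Thus $\psi(X)$ has moved appreciably while the edge was balanced. Let $N_t$ be the sum of the increments of $\psi(X)$ over those jumps before $t\wedge\zeta_p$ which are made from a state with $\eps<\Theta<1-\eps$. Then $\diam\psi(S)\le2\sup|N|$. The expected time spent in such states is $s\pi$. Splitting $N$ into a martingale and a drift and using \eqref{eq:psi}, we get
\[
\E\sup|N|\lesssim\sqrt{\cD(\psi)s\pi}+\sqrt{\Lambda\cD(\psi)}\,s\pi\lesssim K^8\sqrt{\pi/\kappa}.
\]
By Markov's inequality, $K^{-3}\lesssim\pi+K^{14}\sqrt\pi$, which proves the claim.
\end{proof}

\section{Two-arm inequalities}\label{sec:arms}

For $i,j\in A$, define the \textbf{two-arm weight}
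\[
M_A(i,j)=\sum_{\alpha,\alpha'}c(\alpha)c(\alpha')\det\Gr_q^A[(\alpha\cup\alpha')\setminus A],
\]
where $\alpha,\alpha'$ are arms of $A$ at $i$ and $j$ which are disjoint outside $A$. We also allow $j\notin A$, in which case $\alpha'$ is a path from $j$ in $V\setminus A$. A set in place of $i$ or $j$ denotes a sum over that set.

\subsection{Moving an arm}

\begin{lemma}\label{lem:triangle}
Let $I,J$ be non-empty sets which partition $A$, and let $y\notin A$. Then
\begin{align}
M_A(I,J)&\ge\tfrac12\nu_A(I)\nu_A(J)M_A(A,A),\label{eq:tri1}\\
M_A(A,y)&\le\frac{M_A(I,y)}{\nu_A(I)}+\frac{h_{q,A}(y)}{\Cp_q(A)}\cdot\frac{M_A(I,J)}{\nu_A(I)\nu_A(J)}.\label{eq:tri2}
\end{align}
\end{lemma}
\begin{proof}
Write $h=h_{q,A}$ and $e=e_{q,A}$, and set $e(y)=h(y)$ for $y\notin A$. Consider the killed walk conditioned to avoid $A$, with cemetery $\partial$. For each $i\in A$, add three new states called copies of $i$. No state jumps to a copy, and a copy jumps to $v$ with probability $c_{iv}h(v)/e(i)$ and to $\partial$ with probability $q/e(i)$. Wilson's algorithm \cite{Wil} for this chain produces a random tree directed towards $\partial$, whose law does not depend on the order of the states.

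The Green function on $V\setminus A$ is conjugate to $\Gr_q^A$. So the branches from $i$ and $j$, using distinct copies for points of $A$, are disjoint before $\partial$ with probability
\[
U(i,j)=\frac{q^2M_A(i,j)}{e(i)e(j)}.
\]
Meeting before $\partial$ is an equivalence relation, and therefore $U(i,j)\le U(i,k)+U(k,j)$. Let $\bar U$ denote the average of $U$ over sets, with weights $e$. Then $\bar U(I,I)$ and $\bar U(J,J)$ are at most $2\bar U(I,J)$, and hence so is $\bar U(A,A)$. This is \eqref{eq:tri1}. Likewise $\bar U(A,y)\le\bar U(I,y)+\bar U(I,J)$, which is \eqref{eq:tri2}.
\end{proof}

\subsection{Finding two arms}

The non-zero eigenvalues lie in $O(L)$ intervals $[2^k\lambda_2,2^{k+1}\lambda_2)$. Let $[1/s_*,2/s_*)$ be the one which contributes most to $t_*^2$, let $\Pi$ be the corresponding spectral projection, and put $\rho=1/(qs_*)\ge1$. Since $nB_q\le2t_*^2$,
\begin{equation}\label{eq:band}
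B_q\lesssim Ls_*^2\,\Pi(x,x).
\end{equation}

\begin{proposition}\label{prop:Phi}
There is an invariant embedding $\Phi$ such that
\begin{equation}\label{eq:Phi}
\cD(\Phi)\lesssim\rho\wedge\cL,\qquad\E|\Phi(X_u)-\Phi(X_0)|^2\gtrsim\rho u/L^3\quad(u\le s_*),
\end{equation}
and such that, for every $A\subset V$ and every signed measure $m\ne0$ on $A$ with total mass zero,
\begin{equation}\label{eq:dipole}
\frac{qM_A(A,A)}{\Cp_q(A)}\ge\frac{|\Phi(m)|^2}{\ip m{\Gr_qm}}.
\end{equation}
\end{proposition}
\begin{proof}
Merge $A$ into one vertex, adding up its conductances and its killing rates. The Green function at this vertex is $1/\Cp_q(A)$. Apply the analogue of \eqref{eq:lerw} in the merged network and sum over all $n$ starting points. The paths through the merged vertex contribute the left side of \eqref{eq:dipole}. By \eqref{eq:chain} and \eqref{eq:det0}, a path $\gamma$ avoiding $A$ contributes
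\[
qW^A_q(\gamma)\frac{\Cp_q^\gamma(A)}{\Cp_q(A)}=qW_q(\gamma)\frac{\det_0\Gr_q^\gamma[A]}{\det_0\Gr_q[A]}\le qW_q(\gamma)\frac{\ip m{\Gr^\gamma_qm}}{\ip m{\Gr_qm}},
\]
where the inequality holds because $0\preceq\Gr_q^\gamma\preceq\Gr_q$. The contributions add up to $n=\sum_\gamma qW_q(\gamma)$. So \eqref{eq:dipole} holds as soon as
\begin{equation}\label{eq:need}
|\Phi(m)|^2\le\sum_x\E_x\ip m{(\Gr_q-\Gr_q^{\gamma^q})m}.
\end{equation}

Let $\theta(z)=\Pi\mathbf 1_z$, so that $|\theta|^2=\Pi(x,x)$ and $\cD(\theta)\le4|\theta|^2/s_*$. Cut time into intervals, starting a new one whenever $\theta(X)$ has moved by more than $|\theta|/2$ from its value at the start of the current one. By Lemma \ref{lem:LZ}, each interval lasts for a time $\gtrsim s_*$ with probability at least $1/2$. So $O(\rho)$ intervals start before $\zeta_q$, on average. Assign each vertex of $\gamma=\gamma^q$ to the interval of its last visit. This splits $e_{q,\gamma}$ into non-zero measures $e_i$, of masses $a_i$, with $|\Pi e_i|\ge a_i|\theta|/2$. Define $\Phi$ by
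\[
|\Phi(m)|^2=\sum_x\E_x\sum_i\ip m{\Gr_qe_i}^2/a_i .
\]
The symmetric matrix $\ip{e_i}{\Gr_qe_j}$ has non-negative entries and row sums $a_i$, so it is at most $\operatorname{diag}(a_i)$ as a quadratic form. Also $\ip m{(\Gr_q-\Gr_q^\gamma)m}$ is the supremum of $\ip m{\Gr_qm'}^2/\ip{m'}{\Gr_qm'}$ over signed measures $m'$ on $\gamma$. Taking $m'$ in the span of the $e_i$ gives \eqref{eq:need}.

By transitivity, $\cD(\Phi)=2\E\sum_i\ip{\Gr_qe_i}{\Delta\Gr_qe_i}/a_i$. Each summand is at most one, and there are at most $|\gamma|$ of them. This gives the first half of \eqref{eq:Phi}. Similarly,
\[
\E|\Phi(X_u)-\Phi(X_0)|^2=2\E\sum_i\ip{\Gr_qe_i}{(I-e^{-u\Delta})\Gr_qe_i}/a_i\gtrsim us_*\Pi(x,x)\,\E\Cp_q(\gamma)
\]
for $u\le s_*$. Lemma \ref{lem:fat}, with $A=\emptyset$, $w=1/q$ and $\eps=1/20$, gives $\E\Cp_q(\gamma)\gtrsim\kappa_q/L^2$. Now use \eqref{eq:band}.
\end{proof}

\subsection{Counting}

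Two arms of a short path $\eta$, together with the segment of $\eta$ between them, form a long path. We now bound the weight with which each long path arises in this way.

\begin{lemma}\label{lem:count}
Let $p=1/s\in[q,1]$ and write $\widehat W(\eta)=W_p(\eta)/\Cp_q(\eta)$.
\begin{enumerate}[(a)]
\item For every $\kappa'>0$,
\[
\sum_{\eta:\,\Cp_p(\eta)\le\kappa'}\widehat W(\eta)\sum_{f\in\eta}M_\eta(I_f,J_f)\lesssim s^2\kappa'\,\frac{n\cL}q .
\]
\item Let $R\subset E$, and write $z$ for the last vertex of $\eta$. Then
\[
\sum_{\eta\text{ with no edge in }R}\widehat W(\eta)\sum_{f\in\eta}\ \sum_{y\notin\eta:\,zy\in R}c_{zy}M_\eta(I_f,y)\lesssim sL\,\frac{n\cL}q .
\]
\item If $y\notin A$, then, summing over paths $\sigma$ from $y$ in $V\setminus A$,
\[
\sum_\sigma\frac{W_p^A(\sigma)}{\Cp_q^A(\sigma)}M_{A\cup\sigma}(A,\sigma)\lesssim sL\,M_A(A,y).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
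We first show that for disjoint sets $D,S,\alpha,\beta$ with $S\neq\emptyset$,
\begin{equation}\label{eq:swap}
\frac{\det\Gr^D_p[S\cup\beta]\,\det\Gr_q^{D\cup S\cup\beta}[\alpha]}{\Cp^D_q(S\cup\beta)}\le\frac{\det\Gr^D_q[S\cup\alpha]\,\det\Gr_p^{D\c
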